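\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\Had}{\mathbb{H}_{\mathrm{ad}}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\tC}{\widetilde{\mathscr{C}}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
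\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\hR}{\widehat{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Map}{Map}

\title{A duality resolution of the $K(2)$--local sphere at $p=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At the prime $2$, the duality resolution has been available only for the norm one subgroups of the Morava stabilizer group, and its middle map has been known only approximately. We construct a self-dual resolution of length four for the whole group $\bS_2$ and give all of its maps in closed form. It is the unique smallest resolution by modules induced from sign characters of finite subgroups of $\bS_2/\{\pm1\}$. We extend it to $\G_2$ and realize it as a resolution of $L_{K(2)}S^0$. We also give an exact formula for the middle map of the original resolution. The formulas come from a discrete group acting cocompactly on the product of hyperbolic $3$--space with a line, whose homotopy fixed points on Morava $E$--theory are the $K(2)$--local sphere.
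\end{abstract}

\maketitle

\section{Introduction}

The $K(2)$--local sphere is the homotopy fixed point spectrum of the Morava stabilizer group $\G_2$ acting on Morava $E$--theory. At small primes this group has $p$--torsion, and one studies it by assembling it from its finite subgroups. At $p=3$, Goerss, Henn, Mahowald and Rezk \cite{GHMR} built a resolution of length three for the norm one subgroup $\G_2^1$. Since $\G_2\cong\G_2^1\times\Z_3$, two copies of it give a resolution of length four for $\G_2$, which they realized as a resolution of $L_{K(2)}S^0$.

At $p=2$, the analogue of the first step is the \emph{algebraic duality resolution}
\begin{equation}\label{eq:old}
0\to\Z_2[[\bS_2^1/G_{24}']]\to\Z_2[[\bS_2^1/C_6]]\to\Z_2[[\bS_2^1/C_6]]\to\Z_2[[\bS_2^1/G_{24}]]\to\Z_2\to0 .
\end{equation}
It is due to the same authors and is established in Beaudry \cite{Bea}. Bobkova and Goerss \cite{BG} realized it topologically. Beaudry, Bobkova and Henn \cite{BBH} extended the resolution and its realization to $\G_2^1$, using Galois-twisted coefficients. It underlies, for example, the work on chromatic splitting in \cite{BGH}.

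Two problems have remained. First, these resolutions reach only half of the sphere. Conjugation by $\bS_2$ exchanges the classes of $G_{24}$ and $G_{24}'$, and \eqref{eq:old} cannot be doubled; see \cite[Remark 1.2.3]{Bea} and the introduction of \cite{BBH}. For the whole group one has Henn's much larger centralizer resolution \cite{Henn}. A smaller hybrid of the two is announced in Barthel and Beaudry \cite[Remark 5.26]{BB}. Second, the middle map of \eqref{eq:old} is given in \cite{Bea} and \cite{BBH} only modulo certain ideals.

We solve both problems. A doubled resolution would have copies of $\Z_2[[\bS_2/G_{24}]]$ in degrees $1$ and $3$. We trade these for the vertices, edges and faces of a tetrahedron. The resulting resolution is self-dual and as small as possible.

Our formulas come from a hyperbolic Coxeter group defined over $\Q(\sqrt{-7})$. The group itself is classical; see Maclachlan and Reid \cite{MR}. There are two precedents for using it in this way. Calegari and Dunfield \cite{CD} and Boston and Ellenberg \cite{BE} studied a Kleinian group over $\Q(\sqrt{-2})$ inside the $3$--adic quaternions, and \cite{BE} shows that a finite index subgroup has analytic pro--$3$ completion. Behrens \cite{Beh} studied the homotopy fixed points of $E$--theory for a different dense arithmetic subgroup, which acts on a building.

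\subsection{Background and notation}

Let $E$ be Morava $E$--theory for the formal group of the curve $y^2+y=x^3$ over $\F_4$, and let $\W=W(\F_4)$. We follow the conventions of \cite[Section 2]{BBH}. Let $\bD$ be the algebra of Hamilton quaternions over $\Q_2$, with basis $1,i,j,k$, maximal order $\cO$ and reduced norm $\det$. Then
\[\bS_2=\cO^\times,\qquad \G_2=\bD^\times/\langle-2\rangle ,\]
and $\G_2/\bS_2=\Gal(\F_4/\F_2)$. The kernels of the norm to $\Q_2^\times/\langle-1,2\rangle\cong\Z_2$ are $\bS_2^1$ and $\G_2^1$. Put $\omega=-(1+i+j+k)/2$ and $\pi=1+2\omega$, and write $[a]$ for the class of $a\in\bD^\times$ in $\G_2$. We use the finite subgroups
\begin{align*}
C_4&=\langle i\rangle, & C_6&=\langle-\omega\rangle, & G_{24}&=\langle i,\omega\rangle,\\
G_8&=\langle C_4,[j-k]\rangle, & G_{12}&=\langle C_6,[j-k]\rangle, & G_{48}&=\langle G_{24},[1+i]\rangle,
\end{align*}
and $G_{24}'=\pi G_{24}\pi^{-1}$. Let $\chi$ be the character of $G_8$ with $\chi(i)=-1$ and $\chi([j-k])=1$. The same letter denotes its restriction to $C_4$ and the corresponding real line.

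A prefix $P$ denotes the quotient by $\{\pm1\}$. All our resolutions are defined over $P\G_2=\bD^\times/\langle-1,2\rangle$ or its subgroups, so the algebraic results apply equally to the Honda formal group. We set
\[G=P\bS_2,\qquad G^1=P\bS_2^1,\qquad \Lambda=\Z_2[[G]],\]
and define the left $\Lambda$--modules
\[I=\Z_2[[\bS_2/G_{24}]],\qquad P=\Z_2[[\bS_2/C_6]],\qquad U=\Z_2[[\bS_2]]\otimes_{\Z_2[C_4]}\chi .\]

Call a $\Lambda$--module \emph{monomial} if it is a direct summand of a finite sum of modules $\Ind_H^G\psi$, with $H$ finite and $\psi\colon H\to\{\pm1\}$ a character. Such a module is free over $\Z_2[[K]]$, where $K\subset G$ is the image of $1+2\cO$. Its \emph{rank} is its rank over this ring. The ranks of $I$, $P$ and $U$ are $1$, $4$ and $6$. We write $L^*=\Hom_\Lambda(L,\Lambda)$, made into a left module by $g\mapsto g^{-1}$ when necessary.

\subsection{Statement of the results}

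\begin{thm}\label{thm:main}
There is an exact sequence of $\Z_2[[\bS_2]]$--modules
\[0\to\sD_4\to\sD_3\to\sD_2\to\sD_1\to\sD_0\to\Z_2\to0,\qquad
\sD_p=\begin{cases} I & p=0,4\\ P\oplus P & p=1,3\\ P\oplus P\oplus U & p=2,\end{cases}\]
whose maps are given by the closed formulas \eqref{eq:D}. The complex $\sD$ is isomorphic to its dual $\sD^*_{4-\bullet}$.
\end{thm}

The ranks of the terms are $1,8,14,8,1$. None of them can be lowered.

\begin{thm}\label{thm:min}
Let $\sB\to\Z_2$ be a resolution of finite length by monomial modules. Then $\rk\sB_p\geq\rk\sD_p$ for all $p$. If equality holds for all $p$, then $\sB\cong\sD$.
\end{thm}

In particular, no choice of maps gives a resolution with the terms of a doubled \eqref{eq:old}, whose ranks would be $1,5,8,5,1$. Also, every finite resolution by permutation modules on finite subgroups of $G$ is strictly larger than $\sD$.

Next we pass to $\G_2$ and to spectra. Let $\W_\phi[[\G_2]]$ be the completed group ring twisted by the Galois action on $\W$.

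\begin{thm}\label{thm:top}
The complex $\W\otimes\sD$ extends to a resolution $\sD^\phi$ of $\W$ by $\W_\phi[[\G_2]]$--modules, in which $I$, $P$ and $U$ are replaced by
\[\W[[\G_2/G_{48}]],\qquad \W[[\G_2/G_{12}]],\qquad \W\otimes\Ind_{G_8}^{\G_2}\chi .\]
There is a tower $L_{K(2)}S^0\simeq\cX_4\to\cX_3\to\cX_2\to\cX_1\to\cX_0=\cE_0$ in which $\cX_p\to\cX_{p-1}$ has fiber $\Sigma^{-p}\cE_p$, where
\[\cE_p=\begin{cases} E^{hG_{48}} & p=0\\ E^{hG_{12}}\vee E^{hG_{12}} & p=1,3\\ E^{hG_{12}}\vee E^{hG_{12}}\vee(E\wedge S^{1-\chi})^{hG_8} & p=2\\ \Sigma^{48}E^{hG_{48}} & p=4.\end{cases}\]
The complex of Morava modules $E_*\cE_\bullet$ is isomorphic to $\Hom^c_\W(\sD^\phi,E_*)$.
\end{thm}

To describe the maps of \eqref{eq:old}, let $\mu$ be the root of $t^2-t+2$ in $2\Z_2$ and let $\lambda=1-\mu$ be the other root. Define elements of $\bS_2$ by
\begin{equation}\label{eq:elts}
\beta=-(1+\lambda\omega),\qquad \rho=j+\mu k,\qquad \tau=-i+\lambda j+k .
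\end{equation}
Since $\lambda\equiv3$ modulo $8$, we may choose $\varpi\in\Z_2^\times\pi$ with $\det\varpi=\lambda$. In the next statement, sums are taken in the group ring.

\begin{thm}\label{thm:half}
The sequence \eqref{eq:old} is exact for the maps given on the canonical generators $c_p$ by
\begin{align*}
\partial c_1&=(\beta-1)c_0,\\
\partial c_2&=(1+\omega+\omega^2)\,\varpi^{-1}(\rho+\tau)\,c_1,\\
\partial c_3&=\pi(1+i+j+k)(1-\beta^{-1})\pi^{-1}c_2 .
\end{align*}
The action of $\bS_2^1$ on this complex extends to a $\Z_2$--linear action of $\G_2^1$.
\end{thm}

Thus the extension to $\G_2^1$ needs no twisted coefficients. The geometric source of these results is the following.

\begin{thm}\label{thm:lattice}
Let $\tG\subset\G_2$ be the discrete group generated by $G_{48}$, $\beta$ and $\rho$. It acts properly and cocompactly by isometries on the product of hyperbolic $3$--space with $\R$. The restriction $H^*(\G_2,M)\to H^*(\tG,M)$ is an isomorphism for every profinite $\Z_2[[\G_2]]$--module $M$, and
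\[L_{K(2)}S^0\simeq E^{h\tG}.\]
\end{thm}

\begin{rem}
We do not give a closed formula for the Galois action on $\W\otimes\sD$. The statements about self-duality and minimality concern the algebraic resolution; we do not prove them for the tower.
\end{rem}

\subsection{Organization of the paper}

Section~\ref{sec:group} recalls the structure of $G$ and lists the relations among the elements \eqref{eq:elts}. Section~\ref{sec:alg} is purely algebraic. It proves Theorems~\ref{thm:main} and~\ref{thm:min} and the first part of Theorem~\ref{thm:half}. Section~\ref{sec:top} introduces the hyperbolic model and proves the remaining statements. The appendix contains the general facts on modules and towers that we use.

\section{The structure of the group}\label{sec:group}

\subsection{The Poincar\'e duality subgroups}

Write $A_4=PG_{24}$, with $2$--Sylow subgroup $V=\{1,i,j,k\}$, and let $C_3=\langle\omega\rangle$. Conjugation by $\omega$ sends $i\mapsto j\mapsto k\mapsto i$. Let $K^1=K\cap G^1$. The groups $K$ and $K^1$ are the isomorphic images of the groups with these names in \cite{Bea}; see \cite[Section 2]{BBH}.

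\begin{prop}[{\cite[Section 2.5]{Bea}}]\label{prop:K}
We have $G=K\rtimes A_4$ and $G^1=K^1\rtimes A_4$. The pro--$2$ groups $K$ and $K^1$ are orientable Poincar\'e duality groups of dimensions $4$ and $3$. Further,
\[H_1(K^1,\Z_2)\cong\Z/4\oplus(\Z/2)^2,\qquad H_2(K^1,\Z_2)=0,\qquad H_3(K^1,\Z_2)\cong\Z_2,\]
and $H_1(K^1,\Z_2)$ is a cyclic $\Z_2[V]$--module.
\end{prop}

Every finite subgroup of $G$ is conjugate into $A_4$. For noncyclic subgroups this is \cite[Section 2.4]{Bea}. For cyclic subgroups it follows from the Skolem--Noether theorem, since the uniformizer $j-k$ normalizes both $C_4$ and $C_6$.

Write $\Lambda=P\oplus P'$, where $P'$ has rank $8$. Let $U^+=\Z_2[[G/\langle i\rangle]]$ and $U^-=U$. The modules $U^\pm$ are indecomposable, also after extension of scalars to $\W$. Indeed, their mod $2$ coinvariants under $K$ restrict to $V$ as a sum of three nonisomorphic indecomposables, and $C_3$ permutes these transitively. By Lemma~\ref{lem:KS}, the indecomposable monomial modules are therefore $P$, $P'$, $U^\pm$ and the indecomposable summands of the modules $\Ind_V^G\psi$. The only one of rank one is $I$.

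\begin{lem}\label{lem:dual}
Let $\sB$ be a bounded complex of monomial modules whose homology is $\Z_2$, in degree $0$. Then $\sB^*$ represents $\RHom_\Lambda(\Z_2,\Lambda)$, and $\sB^*_{4-\bullet}$ is again a bounded complex of monomial modules with homology $\Z_2$ in degree $0$. Dualizing preserves ranks.
\end{lem}

\begin{proof}
For $L=\Ind_H^G\psi$, Shapiro's lemma gives $L^*\cong L$ and $\Ext^q_\Lambda(L,\Lambda)=0$ for $q>0$. So $\sB^*$ computes $H^*(G,\Lambda)\cong H^*(K,\Z_2[[K]])$, which is $\Z_2$ in degree $4$. The action of $G$ is trivial because $K$ is orientable and $\Hom(A_4,\Z_2^\times)=0$. The last claim follows from $L^*\cong\Hom_{\Z_2[[K]]}(L,\Z_2[[K]])$.
\end{proof}

\subsection{The relations}

We have $\lambda+\mu=1$ and $\lambda\mu=2$. In $\bD$,
\[\beta=\mu^{-1}(\lambda+i+j+k),\qquad \det\beta=-1,\qquad \det\rho=-\lambda,\qquad \det\tau=\lambda .\]
In particular, $\beta$ lies in $G^1$ and $\rho$ topologically generates $G/G^1\cong\Z_2$. Reduction modulo $2\cO$ shows that the projection $G\to A_4$ sends $\beta\mapsto\omega^{-1}$, $\rho\mapsto j$ and $\tau\mapsto1$. Put
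\[x=\beta j,\qquad y=\beta k .\]

\begin{lem}\label{lem:rel}
In $G$, the element $\rho^2=\tau^2$ is central, and
\begin{gather*}
\beta\omega=\omega\beta,\qquad \rho i=i\rho,\qquad y=xi,\qquad y\omega=\omega x,\\
x\rho=\rho y=\tau\omega^{-1},\qquad y\rho=\rho x,\qquad x\tau=\tau x=\omega^{-1}\rho,\qquad \rho\omega x=\tau .
\end{gather*}
\end{lem}

\begin{proof}
In $\bD$ we have $\rho^2=\lambda$, $\tau^2=-\lambda$ and $\rho i=-i\rho$. This and the definitions give the first line. Next,
\[\mu x=-1-i+\lambda j+k=\tau-1,\qquad \mu y=-1+i-j+\lambda k,\]
so $x$ commutes with $\tau$. Multiplying out, each of $\mu x\rho$, $\mu\rho y$ and $\mu\tau\omega^{-1}$ equals $-1+i-\lambda j-(1+\mu)k$. Conjugating $x\rho=\rho y$ by $\rho$ gives $\rho x=y\rho$. Finally, in $G$ we have $\tau x=\tau^2\omega^{-1}\rho^{-1}=\omega^{-1}\rho$ and $\rho\omega x=\rho y\omega=\tau$.
\end{proof}

From here until the end of Section~\ref{sec:alg}, sums of group elements are taken in $\Lambda$. Let
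\[N=1+\omega+\omega^2,\qquad N_V=1+i+j+k,\qquad T=N_VN=\sum_{g\in A_4}g .\]
We have $T\beta^{-1}\omega=T\beta^{-1}$ and $T\beta^{-1}x=T$. Since $\omega^{-1}\rho=x\tau$ and $\tau=x\rho\omega$, it follows that
\begin{equation}\label{eq:T}
T\beta^{-1}\rho=T\tau,\qquad T\beta^{-1}\tau=T\rho\omega .
\end{equation}
If $v$ is a vector fixed by $A_4$, then $\beta v=xv=yv$. Hence $\rho\beta v=\tau v$ and $\tau\beta v=\omega^{-1}\rho v$, and so
\begin{equation}\label{eq:v}
(\rho+\tau)(\beta-1)v=(\omega^{-1}-1)\rho v .
\end{equation}

\section{The algebraic resolutions}\label{sec:alg}

\subsection{The resolution for $\bS_2^1$}

Let $\tC$ be the sequence $I\to P\to P\to I$, with canonical generators $e_3,e_2,e_1,e_0$ and maps
\[\partial e_1=(\beta-1)e_0,\qquad \partial e_2=N(\rho+\tau)e_1,\qquad \partial e_3=N_V(1-\beta^{-1})e_2 .\]
These are well defined because $\beta$ commutes with $\omega$. We have $\partial^2e_2=0$ by \eqref{eq:v}. By \eqref{eq:T},
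\[\partial^2e_3=T(1-\beta^{-1})(\rho+\tau)e_1=T\rho(1-\omega)e_1=0 .\]

Let $\sC\subset\tC$ be the $\Z_2[[G^1]]$--subcomplex generated by $e_0$, $e_1$, $\rho^{-1}e_2$ and $\rho^{-1}e_3$. Then $\tC=\Ind_{G^1}^G\sC$. Since $\varpi^{-1}\rho\in G^1$, we may also use the generators $c_0=e_0$, $c_1=e_1$, $c_2=\varpi^{-1}e_2$ and $c_3=\varpi^{-1}e_3$. As $\pi$ commutes with $\omega$ and $\pi^2$ is central, this identifies $\sC$ with the complex of Theorem~\ref{thm:half}.

\begin{prop}\label{prop:half}
The complex $\sC$ is a resolution of $\Z_2$. Hence $\tC$ is a resolution of $\Z_2[[G/G^1]]$.
\end{prop}

\begin{proof}
The first two steps follow the method of \cite[Section 3.1]{Bea}. The terms of $\sC$ are free over the local ring $\Z_2[[K^1]]$, of ranks $1,4,4,1$. Let $Z_0$ be the kernel of the augmentation of $\sC_0$, and let $Z_p=\ker(\sC_p\to\sC_{p-1})$ for $p>0$.

The element $\beta_0=\beta\omega$ lies in $K^1$. The isomorphism $H_0(K^1,Z_0)\cong H_1(K^1,\Z_2)$ takes $\partial e_1$ to the class of $\beta_0$. The group $H_1(K^1,\Z_2)$ is a cyclic module over the local ring $\Z_2[V]$, so its unique maximal submodule is the kernel of $\det\colon H_1(K^1,\Z_2)\to\{\pm1\}$. Since $\det\beta_0=-1$, the class of $\beta_0$ is a generator. By Nakayama's lemma, $\sC_1\to Z_0$ is onto.

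Since $H_1(K^1,Z_0)\cong H_2(K^1,\Z_2)=0$, the module $H_0(K^1,Z_1)$ is an ideal of index $16$ in $H_0(K^1,\sC_1)=\Z_2[V]e_1$. It contains the image of $\partial(j\rho^{-1}e_2)$, which is
\[N(j+1)e_1=(3+i+j+k)e_1 .\]
The characters of $V$ take the values $6,2,2,2$ on $3+i+j+k$, so this element already generates an ideal of index $16$. Therefore $\sC_2\to Z_1$ is onto, and $\sC_2\to\sC_1$ is injective on coinvariants.

The group $K^1$ has cohomological dimension $3$, so $Z_2$ is free over $\Z_2[[K^1]]$. Its rank is one, because $H_0(K^1,Z_2)\cong H_3(K^1,\Z_2)$. Write $\partial(\rho^{-1}e_3)=cu$, where $u$ generates $Z_2$ and $c\in\Z_2[[K^1]]$. In the basis $\{\rho^{-1}ge_2\}_{g\in V}$ of $\sC_2$, the coordinates of $cu$ are the elements
\[1-\rho^{-1}g\beta_0^{-1}g^{-1}\rho .\]
The $V$--conjugates of $\beta_0$ generate $H_1(K^1,\Z_2)$, so these coordinates generate the augmentation ideal as a right ideal. They all lie in $c\,\Z_2[[K^1]]$. If $c$ were not a unit, the maximal ideal of $\F_2[[K^1]]$ would be principal. This contradicts $\dim H_1(K^1,\F_2)=3$. So $c$ is a unit and $\sC_3\to Z_2$ is an isomorphism.
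\end{proof}

\subsection{The resolution for $\bS_2$}

We first write down a larger complex $\sF$, whose formulas are shorter. Its terms, with their canonical generators, are
\[\sF_0=Iv,\qquad \sF_1=Pe\oplus\Lambda f,\qquad \sF_2=\Lambda m\oplus\Lambda l\oplus Uq,\qquad \sF_3=\Lambda s\oplus Pn,\qquad \sF_4=Io .\]
Thus $A_4$ fixes $v$ and $o$, the element $\omega$ fixes $e$ and $n$, we have $iq=-q$, and $f,m,l,s$ are free generators. Define
\begin{align*}
\partial e&=(\beta-1)v, & \partial f&=(\rho-1)v,\\
\partial m&=(1-\omega^{-1})f+(\rho+\tau)e, & \partial l&=(1-y)f+(\rho-1)e,\\
\partial q&=(1-i)f, & \partial s&=(1-\omega^{-1})l+(x-1)m-xq,\\
\partial n&=N\big((1-\tau)m+(\rho+\tau)l-\rho q\big), & \partial o&=N_V(1-\beta^{-1})n+T(\rho\omega-\beta^{-1})s .
\end{align*}

\begin{lem}
The sequence $\sF$ is a complex.
\end{lem}

\begin{proof}
We have $\partial^2m=0$ by \eqref{eq:v}. Expanding the other terms gives
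\begin{align*}
\partial^2q&=(1-i)\rho v,\\
\partial^2l&=(\rho x-y\rho)v,\\
\partial^2s&=(\omega^{-1}y-x\omega^{-1}+xi-y)f+(x\rho-\tau+x\tau-\omega^{-1}\rho)e,\\
\partial^2n&=N(\tau\omega^{-1}-\rho y+\rho i-\tau y)f+N(\rho^2-\tau^2)e .
\end{align*}
All of these vanish by Lemma~\ref{lem:rel}; for the last one, note that $\tau y=\tau xi=\omega^{-1}\rho i$. By \eqref{eq:T} and $\rho\omega x=\tau$, the coefficients of $l$, $m$ and $q$ in $\partial^2o$ are
\begin{align*}
l\colon&\quad T(\rho-\rho\omega)+T(\rho\omega-\rho)=0,\\
m\colon&\quad T(1-\tau-\beta^{-1}+\rho\omega)+T(\tau-\rho\omega-1+\beta^{-1})=0,\\
q\colon&\quad -T(\rho-\tau)-T(\tau-1)=T(1-\rho).
\end{align*}
Finally, $T(1-\rho)i=T(1-\rho)$ and $iq=-q$. Since $U$ is torsion free, $T(1-\rho)q=0$.
\end{proof}

Let $\nu=N/3$ and $\eta=(1-\omega)/3$. Then $\nu$ is idempotent, $\Lambda\nu\cong P$, and $\eta(1-\omega^{-1})=1-\nu$. Define $\sD$ to be the quotient of $\sF$ by the subcomplex generated by $\eta m$, $\eta s$ and their boundaries. In the quotient, $\omega$ fixes $m$ and $s$. Put $\bar f=\nu f$ and $\bar l=\nu l$. The relations $\partial(\eta m)=0$ and $\partial(\eta s)=0$ eliminate $(1-\nu)f$ and $(1-\nu)l$:
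\[f=\bar f-\eta(\rho+\tau)e,\qquad l=\bar l-\eta x(m-q).\]
Therefore
\[\sD_0=Iv,\qquad \sD_1=Pe\oplus P\bar f,\qquad \sD_2=Pm\oplus P\bar l\oplus Uq,\qquad \sD_3=Ps\oplus Pn,\qquad \sD_4=Io .\]
With $f$ and $l$ standing for the expressions just given, the differentials are
\begin{equation}\label{eq:D}
\begin{aligned}
\partial e&=(\beta-1)v, & \partial\bar f&=\nu(\rho-1)v,\\
\partial m&=\nu(\rho+\tau)e, & \partial\bar l&=\nu\big((1-y)f+(\rho-1)e\big),\\
\partial q&=(1-i)f, & \partial s&=\nu\big((x-1)m-xq\big),\\
\partial n&=N\big((1-\tau)m+(\rho+\tau)l-\rho q\big),\quad & \partial o&=N_V(1-\beta^{-1})n+T(\rho-\beta^{-1})s .
\end{aligned}
\end{equation}

\begin{thm}\label{thm:exact}
The complex $\sD$ is a resolution of $\Z_2$.
\end{thm}

\begin{proof}
Define $\kappa\colon\sF_p\to\tC_{p-1}$ by
\[\kappa(f)=e_0,\qquad \kappa(l)=-e_1,\qquad \kappa(n)=-e_2,\qquad \kappa(o)=-e_3,\]
and let it vanish on $v,e,m,q,s$. The formulas for $\sF$ show that $\kappa\partial=\partial\kappa$. Since $\kappa$ kills $m$ and $s$, it factors through a surjection $\kappa\colon\sD\to\tC$ of degree $-1$.

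Let $s'=\beta^{-1}s$, another generator of $Ps$ fixed by $\omega$. Define $\iota\colon\tC\to\ker\kappa$ by
\[\iota(e_0)=v,\qquad \iota(e_1)=e,\qquad \iota(e_2)=3m,\qquad \iota(e_3)=Ts' .\]
We have $Tq=0$ and $\partial(Ts')=T(1-\beta^{-1})m-Tq$, so $\iota$ is a chain map. It is injective. Its cokernel is the complex
\[Ps'/\Lambda Ts'\longrightarrow Uq\longrightarrow\ker(P\bar f\to I),\qquad s'\mapsto-\nu jq,\quad q\mapsto(1-i)\bar f,\]
in degrees $3$, $2$ and $1$.

Consider the solid tetrahedron with vertex set $A_4/C_3=V$. Its augmented chain complex is the exact sequence
\[0\to\Z_2\to\Z_2[A_4/C_3]\to\Ind_{\langle i\rangle}^{A_4}\chi\to\Z_2[A_4/C_3]\to\Z_2\to0 .\]
If $q$ is the edge from $i$ to $1$, then $Njq$ is the boundary of the face $\{i,j,k\}$. Inducing up to $G$ therefore shows that the cokernel of $\iota$ is exact. So $\iota$ is a quasi-isomorphism.

By Proposition~\ref{prop:half}, the long exact sequence of $\kappa$ gives $H_p(\sD)=0$ for $p\geq2$, together with an exact sequence
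\[0\to H_1(\sD)\to\Z_2[[G/G^1]]\xrightarrow{\ \rho-1\ }\Z_2[[G/G^1]]\to H_0(\sD)\to0 .\]
The connecting map is $\rho-1$ because $\partial\bar f=\nu(\rho-1)v$. Since $\rho$ topologically generates $G/G^1\cong\Z_2$, this map is injective with cokernel $\Z_2$.
\end{proof}

\subsection{Minimality and duality}

The unique simple quotient of $P$ is $\F_2$, and the quotient map is the augmentation modulo $2$. Taking augmentations in \eqref{eq:D}, we see that:
\begin{itemize}
\item[(M1)] the image of $\sD_2\to\sD_1$ lies in the radical of $\sD_1$;
\item[(M2)] the image of the projection of $\partial\colon\sD_3\to\sD_2$ to $Pm\oplus P\bar l$ lies in the radical.
\end{itemize}

\begin{prop}\label{prop:unique}
Let $A$ be $\Z_2$ or $\W$. Let $\sB\to A$ be a resolution of length four by finitely generated $A[[G]]$--modules. Suppose that $\sB_0\cong\sB_4\cong A\otimes I$, that $\sB_1$ and $\sB_3$ are projective, and that $\sB_2$ is the sum of $A\otimes U$ and a projective module. Then $\sB$ is the direct sum of $A\otimes\sD$ and a contractible complex of projective modules.
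\end{prop}

\begin{proof}
We omit $A$ from the notation. Let $Z=\ker(\sB_2\to\sB_1)\cong\sB_3/\sB_4$. Then
\[\Ext^1(U,Z)\cong H^2(\langle i\rangle,\chi\otimes I)\cong H^1(\langle i\rangle,I)=0,\]
since $I$ is an inverse limit of permutation modules of finite rank. The same holds for $\sD$ in place of $\sB$. Hence an isomorphism $\sD_0\cong\sB_0$ compatible with the augmentations, and its inverse, lift to chain maps $\sD\to\sB\to\sD$. Here degrees $1$ and $3$ use projectivity, degree $2$ uses the vanishing of $\Ext^1$, and degree $4$ is obtained by restriction.

Let $\theta$ be the composite. By Lemma~\ref{lem:KS}, $\sD$ is the sum of a complex on which $\theta$ is invertible and a complex $\sK$ on which it is topologically nilpotent. We have $\sK_0=0$, so $\sK$ is exact. Then $\sK_1=0$ by (M1), and so $\sK_2$ is a quotient of $\sD_3$. All simple quotients of $\sD_3$ are trivial modules, whereas $U$ maps onto $\F_2[A_4/V]$. Hence $\sK_2$ is a sum of copies of $P$, and $\sK_3\to\sK_2$ splits. By (M2), $\sK_2=0$. Now $\sK_4\cong\sK_3$ is a projective summand of $I$, and is therefore zero.

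So $\theta$ is an automorphism and $\sB\cong\sD\oplus\sB'$. The complex $\sB'$ is exact, and its terms are projective by the Krull--Schmidt theorem. It is therefore contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Exactness is Theorem~\ref{thm:exact}. By Lemma~\ref{lem:dual}, $\sD^*_{4-\bullet}$ is a resolution of $\Z_2$ with the same terms as $\sD$. By Proposition~\ref{prop:unique}, it is isomorphic to $\sD$.
\end{proof}

To prove Theorem~\ref{thm:min} we use invariants that do not depend on the resolution. For a finite $\F_2[[G]]$--module $M$, let $b_p(M)$ be the rank of the map induced on $H^p$ by
\[\RHom_\Lambda(\Z_2,\Lambda)\otimes^{\mathbb{L}}_\Lambda M\to\RHom_\Lambda(\Z_2,M).\]
For a monomial module $L$, let $t_M(L)$ be the rank of $L^*\otimes_\Lambda M\to\Hom_\Lambda(L,M)$. If $\sB$ is as in Lemma~\ref{lem:dual}, then the displayed map factors through $\sB^*\otimes_\Lambda M\to\Hom_\Lambda(\sB,M)$. Hence
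\begin{equation}\label{eq:bound}
t_M(\sB_p)\geq b_p(M).
\end{equation}

The function $t_M$ is additive, and $t_M(\Ind_H^G\psi)$ is the rank of the norm $M_H\to M^H$. We use three modules on which $G$ acts through $A_4$:
\[\F_2,\qquad M_1=\ker(\F_2[A_4/C_3]\to\F_2),\qquad M_2=\cO/2 ,\]
where the action on $M_2$ is by left multiplication. The element $N_V$ kills all three. For $M_2$ this holds because $1+i+j+k=-2\omega$ in $\cO$. Note also that in $\cO$ the element $\omega-1$ is a unit and $1+i$ is a uniformizer. This gives the following values.
\[\begin{array}{c|cccc}
L & P & P' & U^\pm & \text{summands of }\Ind_V^G\psi\\ \hline
\rk L & 4 & 8 & 6 & \leq3\\
t_{\F_2}(L) & 1 & 0 & 0 & 0\\
t_{M_1}(L) & 1 & 2 & 1 & 0\\
t_{M_2}(L) & 0 & 4 & 2 & 0
\end{array}\]

\begin{lem}\label{lem:b}
We have $b_1(M_1)=b_2(\F_2)=b_2(M_2)=2$.
\end{lem}

\begin{proof}
Let $M$ be one of the three modules, and let $p$ be $1$ or $2$. We first claim that $b_p(M)$ is the rank of
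\[H^p(\sD^*\otimes_\Lambda M)\to H^p(\Hom_\Lambda(\sD,M)).\]
Consider the spectral sequence $\Ext^q_\Lambda(\sD_r,M)\Rightarrow H^{r+q}(G,M)$. Its column $r=0$ is $H^*(A_4,M)$. This consists of permanent cycles, because $A_4$ is a retract of $G$ and $M$ is inflated from it. So $H^p(\Hom_\Lambda(\sD,M))$ injects into $H^p(G,M)$.

Dually, consider $\Tor^\Lambda_q(\sD^*_{4-r},M)\Rightarrow H_{r+q}(G,M)$. No differential hits the column $r=0$, for the same reason, and the column $r=1$ vanishes for $q>0$. So $H^p(\sD^*\otimes^{\mathbb{L}}_\Lambda M)\to H^p(\sD^*\otimes_\Lambda M)$ is onto. This proves the claim.

For $M_2$, both complexes vanish in degrees $1$ and $3$. Hence $b_2(M_2)=t_{M_2}(\sD_2)=2$.

For $\F_2$, the summand $Pm\oplus P\bar l$ gives a two-dimensional subspace of $\sD_2^*\otimes_\Lambda\F_2$, which injects into $\Hom_\Lambda(\sD_2,\F_2)$. It consists of cocycles by (M2), and the target has no nonzero coboundaries by (M1). With \eqref{eq:bound}, this gives $b_2(\F_2)=2$.

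For $M_1$, the subspace $M_1^{C_3}=(1+i)M_1$ is a trivial submodule $\F_2$. In degree $1$, both complexes are therefore $\F_2^2$ and agree with the complexes for this submodule. So does $\Hom_\Lambda(\sD_0,M_1)$, and hence the coboundaries in degree $1$ vanish. It remains to see that $\sD_1^*\otimes_\Lambda M_1\to\sD_2^*\otimes_\Lambda M_1$ is zero. Its components in the copies of $P^*\otimes_\Lambda M_1$ vanish by (M1). Its component in $U^*\otimes_\Lambda M_1=M_1/(1+i)M_1$ vanishes because it factors through $U^*\otimes_\Lambda\F_2$. Hence $b_1(M_1)=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
The modules $\sB_0$ and $\sB_4$ are nonzero, since $\sB$ is a free resolution over $\Z_2[[K]]$ and $K$ has cohomological dimension $4$.

The table gives $\rk L\geq4t_{M_1}(L)$ for monomial $L$, with equality only if $L$ is projective. By \eqref{eq:bound} and Lemma~\ref{lem:b}, $\rk\sB_1\geq8$, with equality only if $\sB_1$ is projective. Applying this to $\sB^*_{4-\bullet}$ gives the same conclusion for $\sB_3$. Likewise, $\sB_2$ has two summands $P$ and a further summand $P'$ or $U^\pm$. So $\rk\sB_2\geq14$, with equality only if $\sB_2\cong P\oplus P\oplus U^\pm$.

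Suppose that all the ranks agree with those of $\sD$. Then $\sB_0\cong\sB_4\cong I$. The alternating sum of the traces of $i$ on $H_0(K,\sB_p)\otimes\Q$ depends only on $H_*(K,\Z_2)$, so it is the same for $\sB$ and $\sD$. Projective modules contribute $0$ to this sum and $U^\pm$ contributes $\pm2$. Hence the summand of $\sB_2$ is $U$, and Proposition~\ref{prop:unique} gives $\sB\cong\sD$.
\end{proof}

\section{The topological resolution}\label{sec:top}

\subsection{A hyperbolic tetrahedron}

Let $F=\Q(\mu)=\Q(\sqrt{-7})\subset\Q_2$, and fix also an embedding $F\subset\mathbb{C}$. Complex conjugation exchanges $\lambda$ and $\mu$. The algebra $\bB$ of Hamilton quaternions over $F$ lies both in $\bD$ and in $\mathbb{C}\otimes_F\bB\cong M_2(\mathbb{C})$. On the latter, let $u\mapsto u^\dagger$ be the composite of complex and quaternion conjugation. Its fixed vectors are
\[u=u_0+(\mu-\lambda)(u_1i+u_2j+u_3k),\quad u_r\in\R,\qquad\text{with}\quad\det u=u_0^2-7(u_1^2+u_2^2+u_3^2).\]
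The lines $[u_0:u_1:u_2:u_3]$ on which $\det$ is positive form hyperbolic $3$--space $X$. The formula $g\cdot u=gug^\dagger$ defines a faithful action of $\bB^\times/F^\times$ on $X$ by orientation preserving isometries.

Let $\Gamma=P\tG\subset\bB^\times/\langle-1,2\rangle$. It is generated by $\fS_4=PG_{48}$, by $\rho$, and by
\[\xi=\beta(j-k)=-\lambda i-\mu j+k .\]
In $\bB$ we have $\xi^2=2$ and $\xi\rho=-\rho\xi$. So $\xi$ and $\rho$ act on $X$ as commuting involutions.

Define $\deg\colon\Gamma\to\Z$ by $\det g\in\pm2^{\Z}\lambda^{\deg g}$. Then $\deg\rho=1$, and the kernel $\Gamma^1$ of $\deg$ is $\Gamma\cap P\G_2^1$. By unique factorization in $\Z[\mu]$, a scalar in $\Gamma$ is represented by an element of $\pm\lambda^\Z\mu^\Z$. So the kernel of the action on $X$ is generated by $\rho^2$, and $\Gamma^1$ acts faithfully.

Computing $gg^\dagger$ for $g=1,\beta,\tau,\rho$ gives the points
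\[v_1=[1:0:0:0],\quad v_2=\beta v_1=[5:1:1:1],\quad v_3=\tau v_1=[4:1:0:1],\quad v_4=\rho v_1=[3:1:0:0].\]
Let $\Delta$ be the tetrahedron they span. The group $\fS_4$ fixes $v_1$ and acts on $(u_1,u_2,u_3)$ by the rotations of a cube. We have $\rho v_2=v_3$ and $\xi v_1=v_2$. Hence $\rho$ and $\xi$ preserve $\Delta$ and permute its vertices as $(14)(23)$ and $(12)(34)$.

The cone of $\Delta$ at $v_1$ is $u_1\geq u_3\geq u_2\geq0$, which is a chamber for the symmetry group of the cube. So the dihedral angles along $v_1v_2$, $v_1v_3$ and $v_1v_4$ are $60^\circ$, $90^\circ$ and $45^\circ$. By symmetry, opposite edges have equal angles. By Poincar\'e's theorem \cite[Section 7.1]{Rat}, the reflections in the faces of $\Delta$ generate a discrete group $W$, and the translates of $\Delta$ triangulate $X$.

The orientation preserving subgroup $W^+$ is generated by rotations about the edges of $\Delta$. Each of these is conjugate to an element of $\fS_4$ by the symmetries $\rho$ and $\xi$. It follows that the image of $\Gamma$ in the isometry group of $X$ is $W^+\rtimes\langle\rho,\xi\rangle$.

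Let $\cA$ and $\cA'$ be the unions of the $W$--translates of $v_1v_2$ and of $v_3v_4$. These graphs are preserved by elements of even degree and exchanged by elements of odd degree. Thus $\Gamma^1\cong W^+\rtimes\langle\xi\rangle$. Consequently, the action
\[g(u,t)=(gu,t+\deg g)\]
of $\Gamma$ on $Y=X\times\R$ is proper and cocompact.

\subsection{The cells of hyperbolic space}\label{sub:cells}

We give $X$ the following $\Gamma^1$--invariant cell structure. The $1$--skeleton is $\cA$. The link of an edge of $\cA'$ is a hexagon in $\cA$, and the cone on this hexagon from the midpoint of the edge is a $2$--cell. The $3$--cells are the stars of the vertices of $\cA'$, after the edges of $\cA'$ have been bisected.

The group $\Gamma^1$ has one orbit of cells in each dimension. The stabilizers are
\[\fS_4,\qquad\langle\omega,\xi\rangle,\qquad\rho^{-1}\langle\omega,\xi\rangle\rho,\qquad\rho^{-1}\fS_4\rho .\]
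None of these is contained in $G$. So the index two subgroup $\Gamma^1_0=\Gamma^1\cap G$ is also transitive on the cells of each dimension. Its stabilizers are $A_4$, $C_3$, $\rho^{-1}C_3\rho$ and $\rho^{-1}A_4\rho$, and they preserve the orientations of their cells.

\begin{prop}\label{prop:cells}
There is an isomorphism $\Z_2[[G^1]]\otimes_{\Z\Gamma^1_0}C_*(X)\cong\sC$.
\end{prop}

\begin{proof}
Let $e$ be the edge from $v_1$ to $v_2$, so that $\partial e=(\beta-1)v_1$. The edge $\rho^{-1}e$ runs from $v_4$ to $v_3$. By Lemma~\ref{lem:rel}, the element
\[\omega'=\rho^{-1}\omega^{-1}\rho=y\omega x\]
is a rotation of order three about it. The link of $\rho^{-1}e$ is an equilateral hexagon containing $e$, whose vertices lie alternately in the $\langle\omega'\rangle$--orbits of $v_1$ and $v_2$.

The edge $ye$ runs from $v_2$ to $\omega'v_1$. So $\omega'v_1$ is as close to $v_2$ as $v_1$ is. The vertex of the hexagon opposite to $v_2$ is farther away, since the angle between them about the axis is $180^\circ$ instead of $60^\circ$. Hence $ye$ is the next edge of the hexagon, and the corresponding $2$--cell has boundary
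\[(1+\omega'+\omega'^2)(1+y)e=\rho^{-1}N(\rho+\tau)e .\]
This is the formula for $\partial(\rho^{-1}e_2)$ in $\sC$.

The eight edges of $\cA$ at $v_1$ are the outgoing edges $ge$ and the incoming edges $g\beta^{-1}e$, for $g\in V$. Their images under $\rho^{-1}$ are the edges of $\cA'$ at $v_4$, which are dual to the faces of the $3$--cell centered there. With a suitable orientation, the boundary of this cell is therefore $\rho^{-1}N_V(1-\beta^{-1})\rho$ times the $2$--cell above. This is the formula for $\partial(\rho^{-1}e_3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Exactness is Proposition~\ref{prop:half}. The complex $\Z_2[[P\G_2^1]]\otimes_{\Z\Gamma^1}C_*(X)$ restricts to $\sC$ by Proposition~\ref{prop:cells}, since $[\Gamma^1:\Gamma_0^1]=[P\G_2^1:G^1]=2$.
\end{proof}

\begin{prop}\label{prop:tor}
We have $H_*(\Gamma,\Z_2[[P\G_2]])=\Z_2$, concentrated in degree $0$. For every profinite $\Z_2[[\G_2]]$--module $M$, restriction gives an isomorphism $H^*(\G_2,M)\cong H^*(\tG,M)$.
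\end{prop}

\begin{proof}
The space $X$ is contractible, and $\Lambda$ has no higher homology over finite subgroups. So Propositions~\ref{prop:cells} and~\ref{prop:half} give $H_*(\Gamma_0^1,\Lambda)=\Z_2[[G/G^1]]$, in degree $0$. We have $\Gamma\cap G=\Gamma_0^1\rtimes\langle\rho\rangle$, and $\rho-1$ is injective on $\Z_2[[G/G^1]]$ with cokernel $\Z_2$. Hence $H_*(\Gamma\cap G,\Lambda)=\Z_2$. Shapiro's lemma gives the first claim.

It follows that $H_*(\tG,\Z_2[[\G_2]])=\Z_2$. Since $\tG$ acts properly and cocompactly on $Y$, the module $\Z$ has a resolution by finitely generated free $\Z\tG$--modules. Its base change to $\Z_2[[\G_2]]$ is then a free resolution of $\Z_2$, and the second claim follows.
\end{proof}

\subsection{A filtration of the sphere}

Let $S_\W$ be the \'etale extension of the $2$--complete sphere with $\pi_0S_\W=\W$. The Galois group acts on it. The group $\G_2$ acts on $E$ by $E_\infty$--maps \cite{GH}, and there is an equivariant $E_\infty$--map $S_\W\to E$ by \'etale rigidity \cite[Section 7.5]{Lurie}.

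Let $\cM$ be the category of $S_\W$--modules in spectra with a Borel $\Gamma$--action. The homotopy groups of its objects are modules over the twisted group ring $R=\W_\phi[\Gamma]$. Call an object of $\cM$ \emph{cellular} if it is a retract of a finite wedge of objects
\begin{equation}\label{eq:cell}
S_\W\wedge\Gamma_+\wedge_HS^{\sigma-\dim\sigma},
\end{equation}
where $H$ is finite and $\sigma$ is a real representation of $H$. Call it \emph{projective} if all the groups $H$ can be taken to be trivial.

If $L$ is projective, then maps $L\to L'$ up to homotopy correspond to $R$--module maps $\pi_0L\to\pi_0L'$. If $L$ is cellular, then $\pi_*L=\pi_*S_\W\otimes_\W\pi_0L$. Hence a cellular $L$ is projective whenever $\pi_0L$ is a projective $R$--module. This applies to \eqref{eq:cell} when $H\cap G$ has odd order, by Maschke's argument, because $\W$ contains an element of trace one.

\begin{prop}\label{prop:filt}
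There is a sequence $0=M_{-1}\to M_0\to\dots\to M_4\simeq S_\W$ in $\cM$ with cofibers $M_p/M_{p-1}\simeq\Sigma^pL_p$, where
\[L_0=S_\W\wedge(\Gamma/\fS_4)_+,\qquad L_4=S_\W\wedge\Gamma_+\wedge_{\fS_4}S^{\Had-4},\]
the objects $L_1$ and $L_3$ are projective, and $L_2$ is the wedge of a projective object with
\[L_\chi=S_\W\wedge\Gamma_+\wedge_{PG_8}S^{\chi-1}.\]
Here $\Had$ denotes the real quaternions with the conjugation action.
\end{prop}

\begin{proof}
We first filter $Y$. Let $h\colon X\to[0,1]$ be the simplicial map that is $0$ on $\cA$ and $1$ on $\cA'$. We take barycentric coordinates with respect to the representatives of the vertices with $\det u=1$ and $u_0>0$. Elements of even degree preserve $h$, and elements of odd degree replace it by $1-h$. So
\[Y'=\{(u,t)\mid t\in2\Z\pm h(u)\}\]
is $\Gamma$--invariant. It is a simplicial complex, made of copies of $X$ that lie between consecutive integer heights and are glued alternately along $\cA$ and $\cA'$. Its complement is the disjoint union, indexed by $\Gamma/\Gamma^1$, of the translates of
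\[\{(u,t)\mid |t|<h(u)\}\cong(X\setminus\cA)\times(-1,1).\]
Thus $Y$ is obtained from $Y'$ by attaching the products of an interval with the $2$--cells and $3$--cells of Section~\ref{sub:cells}. This adds one orbit of $3$--cells and one orbit of $4$--cells. The stabilizer of such a $3$--cell meets $G$ in a group of order three. The stabilizer of a $4$--cell is conjugate to $\fS_4$, acting by $\Had$.

The vertices of $Y'$ form one orbit, with stabilizer $\fS_4$. The edges with dihedral angle $45^\circ$ form one orbit, with stabilizer $\langle[1+i]\rangle$ acting trivially on the edge. The stabilizer of any other simplex meets $G$ in a group of odd order. Indeed, $\Gamma_0^1$ reverses no edge, so an involution of $\Gamma_0^1$ that preserves a simplex fixes it pointwise. We may assume that the simplex contains $v_1$. The involution then lies in $A_4$, and its axis leaves $v_1$ along edges of angle $45^\circ$.

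For $p\leq2$, let $Y_p$ be the $p$--skeleton of $Y'$. Let $Y_3$ be the union of $Y'$ and the new $3$--cells, and let $Y_4=Y$. Put $M_p=S_\W\wedge(Y_p)_+$. Then $M_4\simeq S_\W$, and $L_0$ and $L_4$ are as claimed. The object $L_2$ is projective. So is $L_3$, being an extension of two projective objects. Finally,
\[L_1\simeq L_1'\vee\big(S_\W\wedge(\Gamma/\langle[1+i]\rangle)_+\big)\]
with $L_1'$ projective. It remains to trade the last summand for $L_\chi$ in degree $2$.

Let $D\subset\fS_4$ be the dihedral group generated by $[1+i]$ and $j$. It contains $PG_8$, and $D/\langle i\rangle$ is the product of $\langle j\rangle$ with the image of either $\langle[1+i]\rangle$ or $PG_8$. Hence $\W_\phi[D/\langle i\rangle]\cong M_2(\Z_2[\Z/2])$. The modules $\W[D/\langle[1+i]\rangle]$ and $\W[D/PG_8]$ are projective of the same rank over this ring, so they are isomorphic. By projectivity, the isomorphism lifts to $S_\W$--modules with an action of $D/\langle i\rangle$. Inflating to $D$ and inducing to $\Gamma$ gives
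\[L_1\simeq L_1'\vee\big(S_\W\wedge(\Gamma/PG_8)_+\big).\]

The cofiber sequence $S(\chi)_+\to S^0\to S^\chi$ induces a cofiber sequence
\[L_\chi\to Q\to S_\W\wedge(\Gamma/PG_8)_+,\qquad Q=S_\W\wedge(\Gamma/\langle[j-k]\rangle)_+ ,\]
and $Q$ is projective. Replace $M_1$ by the pullback $M_1'$ of $M_1\to\Sigma L_1$ along $\Sigma(L_1'\vee Q)\to\Sigma L_1$. Then $M_1'/M_0\simeq\Sigma(L_1'\vee Q)$, and there is a cofiber sequence
\[\Sigma^2L_\chi\to M_2/M_1'\to\Sigma^2L_2 .\]
It splits, because $L_2$ is projective and $\pi_{-1}L_\chi=0$.
\end{proof}

\subsection{The tower}

Define an exact contravariant functor from $\cM$ to $K(2)$--local spectra by
\[\Phi(L)=F_{S_\W}(L,E)^{h\tG}.\]
It takes \eqref{eq:cell} to $(E\wedge S^{\dim\sigma-\sigma})^{h\widetilde H}$, where $\widetilde H\subset\G_2$ is the preimage of $H$. It takes $S_\W$ to $E^{h\tG}$. Let $\hR=\W_\phi[[P\G_2]]$, and for cellular $L$ put $\widehat L=\hR\otimes_R\pi_0L$.

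\begin{lem}\label{lem:E}
For cellular $L$, there is a natural isomorphism $E_*\Phi(L)\cong\Hom^c_\W(\widehat L,E_*)$ of Morava modules.
\end{lem}

\begin{proof}
Let $E'=L_{K(2)}(E\wedge E)$, with $\tG$ and $S_\W$ acting on the second factor. There is a natural map
\[L_{K(2)}(E\wedge\Phi(L))\to F_{S_\W}(L,E')^{h\tG}.\]
It is an equivalence for \eqref{eq:cell}, because $K(2)$--local homotopy fixed points and homotopy orbits agree for finite groups \cite{GS,HS}. It is therefore an equivalence for all cellular $L$.

We have $\pi_*E'\cong\Map^c(\G_2,E_*)$ \cite[Section 1.3]{BG}, which is coinduced over every finite subgroup. So the homotopy fixed point spectral sequence of the target is concentrated in filtration zero. By adjunction, its value is
\[\Hom_{\W_\phi[\tG]}(\pi_0L,\Map^c(\G_2,E_*))\cong\Hom^c_\W(\widehat L,E_*).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
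Only the equivalence remains to be proved. Taking integral homology in Proposition~\ref{prop:filt} shows that $\pi_0L_\bullet$ is a resolution of $\W$ over $R$. Its terms are sums of summands of modules induced from finite subgroups, so they are acyclic for $\hR\otimes_R-$. By Proposition~\ref{prop:tor},
\[\Tor_*^R(\hR,\W)=\W\otimes_{\Z_2}H_*(\Gamma,\Z_2[[P\G_2]])=\W .\]
Hence $\widehat L_\bullet$ is a resolution of $\W$ over $\hR$. It is split as a complex of profinite $\W$--modules, since its terms are torsion free.

The spectra $\Phi(M_p)$ form a tower with fibers $\Sigma^{-p}\Phi(L_p)$. By Lemma~\ref{lem:E}, the complex $E_*\Phi(L_\bullet)$ is a resolution of the constants $E_*\subset E_*E^{hG_{48}}$. So the unit map $L_{K(2)}S^0\to\Phi(M_4)=E^{h\tG}$ is an isomorphism on $E_*$, and hence an equivalence.
\end{proof}

The suspension on the last term comes from the following result of Beaudry, Goerss, Hopkins and Stojanoska. They state the computation for $G_{24}$, and we include the short descent to $G_{48}$.

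\begin{lem}\label{lem:48}
There is an equivalence $\Phi(L_4)\simeq\Sigma^{48}E^{hG_{48}}$.
\end{lem}

\begin{proof}
Let $M=E\wedge S^{-\Had}$. By \cite[Section 13]{BGHS}, there is an equivalence $M\simeq\Sigma^{44}E$ of $E$--modules with $G_{24}$--action. So some class in $\pi_{44}M^{hG_{24}}$ maps to a generator of the free $E_0$--module $\pi_{44}M$. Galois descent gives $\pi_*M^{hG_{24}}\cong\W\otimes_{\Z_2}\pi_*M^{hG_{48}}$. Since $E_0$ is local, some class in $\pi_{44}M^{hG_{48}}$ also maps to a generator. This class defines a $G_{48}$--equivariant equivalence $\Sigma^{44}E\to M$. Finally, $\Phi(L_4)=\Sigma^4M^{hG_{48}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Let $\fS_3=PG_{12}$. The three primitive idempotents of $\W[C_3]$ are central in $\W_\phi[\fS_3]$, so $\W_\phi[\fS_3]\cong M_2(\Z_2)^3$. Inducing its three indecomposable projective modules to $\Gamma$ gives projective objects $Q_0,Q_1,Q_2$ of $\cM$, with $Q_0=S_\W\wedge(\Gamma/\fS_3)_+$.

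The quotient of $\hR$ by its radical is $\W_\phi[\fS_3]/2$. So the $\widehat Q_r$ are the indecomposable projective $\hR$--modules. They restrict to the three distinct indecomposable projective $\W[[G]]$--modules, and $\widehat Q_0$ restricts to $\W\otimes P$.

Let $L$ be a projective object. Choose a wedge $L'$ of copies of the $Q_r$ with $\widehat L'\cong\widehat L$. Since $R$ surjects onto $\hR$ modulo its radical, there is a map $L'\to L$ inducing an isomorphism modulo the radical. It then induces an isomorphism $\widehat L'\cong\widehat L$, and $\Phi(L)\simeq\Phi(L')$ by Lemma~\ref{lem:E}.

We may thus regard the layers of the tower $\Phi(M_\bullet)$ as wedges of copies of the $\Phi(Q_r)$, together with $\Phi(L_0)$, $\Phi(L_\chi)$ and $\Phi(L_4)$. Suppose that some component $\widehat Q_r\to\widehat Q_r$ of a differential in $\widehat L_\bullet$ is an isomorphism. The corresponding map of spectra is an equivalence, so Lemma~\ref{lem:cancel} removes both summands from the tower. Repeat this until no such component remains. We obtain a tower for $L_{K(2)}S^0$ which realizes $\Hom^c_\W(\sD^\phi,E_*)$ for a resolution $\sD^\phi$ of $\W$ over $\hR$.

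Restrict $\sD^\phi$ to $\W[[G]]$. The modules $\widehat L_0$ and $\widehat L_4$ become $\W\otimes I$, and $\widehat L_\chi$ becomes $\W\otimes U$. So Proposition~\ref{prop:unique} applies. All the given summands remain indecomposable, and no component of a differential between them is an isomorphism. By Lemma~\ref{lem:KS}, the restricted complex has no nonzero contractible summand. It is therefore isomorphic to $\W\otimes\sD$.

It follows that the surviving projective summands are exactly two copies of $Q_0$ in each of the degrees $1$, $2$ and $3$. We have $\Phi(Q_0)=E^{hG_{12}}$, $\Phi(L_0)=E^{hG_{48}}$ and $\Phi(L_\chi)=(E\wedge S^{1-\chi})^{hG_8}$. Lemma~\ref{lem:48} identifies the last layer.
\end{proof}

\section{Appendix: Background on modules and towers}

\subsection{Modules}

We use Nakayama's lemma in the form of \cite[Lemma 4.3]{GHMR}. For a finitely generated pro--$2$ group $H$, a map of finitely generated $\Z_2[[H]]$--modules is onto if it is onto on mod $2$ coinvariants. We also use the following standard facts.

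\begin{lem}\label{lem:KS}
Let $C$ be a finitely generated module, or a bounded complex of such, over $\Lambda$, $\W[[G]]$ or $\hR$.
\begin{enumerate}
\item[(a)] Every endomorphism $\theta$ of $C$ splits $C$ into a summand on which $\theta$ is invertible and a summand on which it is topologically nilpotent.
\item[(b)] Indecomposable modules have local endomorphism rings, and the Krull--Schmidt theorem holds.
\item[(c)] Suppose that the terms of $C$ are written as sums of indecomposables, and that no component of a differential is an isomorphism. Then $C$ has no nonzero contractible summand.
\end{enumerate}
\end{lem}

\begin{proof}
The endomorphism ring of $C$ is profinite, so $\theta^{n!}$ converges to an idempotent. Its image and kernel give (a). Part (b) follows from (a), and decompositions are finite because a finitely generated module is finite modulo its radical. In (c), the hypothesis says that the differentials lie in the radical of the additive category of modules. This property passes to summands and fails for a nonzero contractible complex.
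\end{proof}

\subsection{Towers}

Consider a tower $\cX_\bullet$ in which $\cX_p\to\cX_{p-1}$ has fiber $\Sigma^{-p}\cE_p$. It determines maps $d\colon\cE_p\to\cE_{p+1}$.

\begin{lem}\label{lem:cancel}
Suppose that $\cE_p=\cE_p'\vee Z$ and $\cE_{p+1}=\cE_{p+1}'\vee Z'$, and that the component $Z\to Z'$ of $d$ is an equivalence. Then $\cX_p$ can be replaced so that the layers in degrees $p$ and $p+1$ become $\cE_p'$ and $\cE_{p+1}'$, while the other stages and layers are unchanged. On $E_*$, the effect is to cancel the acyclic complex $E_*Z\to E_*Z'$ by Gaussian elimination.
\end{lem}

\begin{proof}
The stage $\cX_{p+1}$ is the fiber of a map $\cX_p\to\Sigma^{-p}\cE_{p+1}$. Let $\cX_p'$ be the fiber of its component $\cX_p\to\Sigma^{-p}Z'$. By the octahedral axiom, $\cX_{p+1}\to\cX_p'$ has fiber $\Sigma^{-p-1}\cE_{p+1}'$, and $\cX_p'\to\cX_{p-1}$ has fiber $\Sigma^{-p}\mathrm{fib}(\cE_p\to Z')$. The latter projects to $\Sigma^{-p}\cE_p'$ by an equivalence. The new map $d$ in degree $p$ is the restriction of the old one to $\mathrm{fib}(\cE_p\to Z')$, which is the formula for Gaussian elimination.
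\end{proof}

\end{document}
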